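\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{subsection}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dz}[1]{\left|#1\right|_{\Z}}

\begin{document}

\title{The stability time of semi-linear Klein-Gordon equations\\ with quadratic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how long small smooth solutions of Klein-Gordon equations with harmonic potential and a nonlinearity of order $\kappa+1$ stay small in the Sobolev norm in which the data are measured. For masses outside an explicit set of Hausdorff dimension zero, data of size $\e$ give solutions of size at most $2\e$ up to time $\e^{-r}$. In dimension one $r$ is arbitrary. In higher dimension it is any number below $4\kappa$ ($\kappa$ even) or $4\kappa+3$ ($\kappa$ odd). In dimension two, for $\kappa\ge2$, these exponents are optimal however large the Sobolev index is: slightly later, some solutions have reached size $\e^{-1/2}$.
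\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

We consider on $\R^d$ the equation
\[
(\partial_t^2-\Delta+|x|^2+m^2)v=F(v),\qquad F(v)=O(v^{\kappa+1}),
\]
with real data of size $\e$ in a Sobolev space of large index $s$ attached to the harmonic oscillator. Local theory keeps the solution of size $\e$ in that space during a time $c\e^{-\kappa}$. The subject of this paper is the true length of this time of stability.

The linear waves do not decay, so the natural comparison is with compact manifolds. On the circle and on spheres, for almost every mass, stability lasts for a time $\e^{-r}$ with $r$ arbitrary, provided $s$ is large with respect to $r$ (Bourgain~\cite{Bo1}, Bambusi~\cite{Ba}, Bambusi, Delort, Gr\'ebert and Szeftel~\cite{BDGS}). This is called almost global stability. Its proofs use gaps of fixed size in the spectrum. Here, as on the torus studied by Delort~\cite{D}, the gaps shrink: near a frequency $\lambda$ they are of order $1/\lambda$.

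Zhang~\cite{Z} proved stability for the above equation and almost every mass, with any $r<4\kappa/3$ if $d\ge2$ and any $r<25\kappa/18$ if $d=1$. Partial normal forms of this kind were developed further by Delort and Imekraz~\cite{DI} on compact manifolds, and by Brun~\cite{Br} for quadratic potentials, with explicit algebraic masses. They yield a fixed power of $\e$. Bambusi, Bernier, Gr\'ebert and Imekraz~\cite{BBGI}, extending a method of Bernier, Faou and Gr\'ebert~\cite{BFG}, then obtained \emph{existence} up to time $\e^{-r}$ for every $r$. Their solutions are controlled only in a norm of index much smaller than $s$, and they leave open whether the norm of index $s$ stays bounded. See also \cite{YL} on Hamiltonian equations with vanishing gaps.

We show that the answer depends on the dimension. Almost global stability holds if $d=1$, and for radial data in any dimension. For general data and $d\ge2$ we prove stability for every $r<r_*$, where $r_*=4\kappa$ for even $\kappa$ and $r_*=4\kappa+3$ for odd $\kappa$. For $d=2$, $\kappa\ge2$ and generic $F$, we prove that it fails for every $r>r_*$, for all the masses considered and all large $s$. For the cubic equation in the plane the exponent $8/3$ of~\cite{Z} is thus replaced by $8$, which cannot be improved. We do not know whether $r_*$ is optimal when $d\ge3$ or $\kappa=1$.

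The exponent arises as follows. The low modes act on the high ones as a time dependent potential. Its time spectrum consists of lines of width $\e^{\kappa'}$, where $\kappa'$ is the even number among $\kappa,\kappa+1$. While this width is smaller than the gap $1/\lambda$, we can find cuts in the spectrum that no resonance crosses. Above $\lambda=\e^{-\kappa'}$ such cuts are no longer available, but a wave needs a time $\e^{-\kappa}\lambda^3$ to double its frequency. This gives $r_*=\kappa+3\kappa'$. For simple spectrum the lines have no width. In the plane, on the contrary, the multiplicities allow a chaotic motion of the low modes, which we steer so as to push a wave upwards at the maximal speed.

Several tools are borrowed. The truncated Birkhoff normal form is used as in \cite{Ba,BFG,BBGI}. Grouping resonant frequencies into separated clusters goes back to Bourgain~\cite{Bo2} (see \cite{BFM} for nonlinear equations), and almost invariant projectors come from adiabatic theory~\cite{Ne}. Horseshoes in resonant normal forms were used by Giuliani, Guardia, Martin and Pasquali~\cite{GGMP}. Choosing a chaotic itinerary in order to gain energy is a classical idea, see Gelfreich and Turaev~\cite{GT}. For growth of Sobolev norms by other mechanisms we refer to \cite{CKSTT,Gu}, and to \cite{Ma} for linear equations.

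\section{The semi-linear Klein-Gordon equation}

\subsection{Sobolev spaces}

Let $\Lambda=(-\Delta+|x|^2+m^2)^{1/2}$. Its eigenvalues are $\om_n=(2n+d+m^2)^{1/2}$, $n\in\N$, with spectral projectors $\Pi_n$. We write $\Pi_{\le\mu}$, $\Pi_{>\mu}$ for the sums of the $\Pi_n$ over $\om_n\le\mu$, $\om_n>\mu$, and $\Pi_A$ for the sum over $n\in A$. The range of $\Pi_{\le N}$ is $\mathcal E_N$. Note that $\om_{n+1}-\om_n$ is comparable to $1/\om_n$.

The space $\sH^\sigma$ has norm $\|u\|_\sigma=\|\Lambda^\sigma u\|_{L^2}$, and $\|u\|=\|u\|_0$. For $\sigma\ge0$ this norm is equivalent to $\|u\|_{H^\sigma}+\|\jx^\sigma u\|$. Hence $\|u\|_{L^\infty}\le C\|u\|_d$, and Moser's inequalities hold:
\begin{equation}\label{moser}
\|fg\|_\sigma\le C(\|f\|_{L^\infty}\|g\|_\sigma+\|g\|_{L^\infty}\|f\|_\sigma),\qquad
\|G(f)\|_\sigma\le C\|f\|_{L^\infty}^p\|f\|_\sigma ,
\end{equation}
the second one for real $f$ bounded in $L^\infty$ and smooth $G(v)=O(v^{p+1})$. We set $\langle f,g\rangle=\int f\bar g$, and denote by $\dz y$ the distance from $y$ to $\Z$.

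\subsection{Statement of main theorems}

Let $\kappa\ge1$ be an integer and $F\in C^\infty(\R,\R)$ with $F(v)=O(v^{\kappa+1})$ at $0$. For real solutions of
\begin{equation}\label{KG}
(\partial_t^2-\Delta+|x|^2+m^2)v=F(v)
\end{equation}
put $\mathcal N_s(t)=(\|v(t)\|_{s+1}^2+\|\partial_tv(t)\|_s^2)^{1/2}$. For $s\ge d$ the Cauchy problem is locally well posed in $\sH^{s+1}\times\sH^s$, and a solution continues as long as $\mathcal N_s$ is bounded. Let $\kappa'$ be the even element of $\{\kappa,\kappa+1\}$, and
\[
r_*=\kappa+3\kappa'.
\]

\begin{defn}
A mass $m>0$ is admissible if for every $q$ there are $c,w>0$ such that $|P(m^2)|\ge cH^{-w}$ for all nonzero $P\in\Z[X]$ of degree at most $q$ with coefficients bounded by $H$.
\end{defn}

This says that $m^2$ is transcendental and is not a $U$-number in Mahler's classification. The other masses form a set of Hausdorff dimension zero, and $e$ and $\pi$ are admissible (see \cite{Bu}). Throughout the paper $m$ is admissible.

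\begin{thm}\label{main1}
Let $r>0$. If $d\ge2$, assume that $r<r_*$ or that the data are radial. There is $s_0$ such that, for every $s\ge s_0$ and every small enough $\e$, data with $\mathcal N_s(0)\le\e$ give a unique solution of \eqref{KG} in $C^0([-\e^{-r},\e^{-r}],\sH^{s+1})\cap C^1([-\e^{-r},\e^{-r}],\sH^s)$, and
\[
\mathcal N_s(t)\le2\e\qquad\text{for }|t|\le\e^{-r}.
\]
\end{thm}

\begin{thm}\label{main2}
Let $d=2$, $\kappa\ge2$, $F^{(\kappa+1)}(0)F^{(\kappa'+1)}(0)\ne0$ and $r>r_*$. There is $s_0$ such that, for every $s\ge s_0$ and every small enough $\e$, some solution of \eqref{KG} with Schwartz data satisfies
\[
\mathcal N_s(0)\le\e,\qquad \mathcal N_s(t)\ge\e^{-1/2}\quad\text{for some }t\in[0,\e^{-r}].
\]
\end{thm}

Theorem \ref{main2} applies to $F=\pm v^3,\pm v^5,\dots$, and shows in particular that zero is Lyapunov unstable in $\sH^{s+1}\times\sH^s$. Its data contain a frequency that tends to infinity as $\e\to0$, so it is compatible with the result of \cite{BBGI} on multiples of a fixed smooth profile.

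\subsection{Properties of spectral projectors}

\begin{lem}\label{proj}
For all $n\ne n'$ and all $k$, one has in operator norm on $L^2$
\[
\text{\rm(i)}\ \ \|\jx^{-1}\Pi_n\|\le C\om_n^{-1/2},\qquad
\text{\rm(ii)}\ \ \|\Pi_nV\Pi_{n'}\|\le C_k\|V\|_{C^{2k}}|\om_n-\om_{n'}|^{-k}.
\]
\end{lem}

\begin{proof}
Both bounds are known. The normalized Hermite functions satisfy $|h_j(y)|\le Cj^{-1/4}$ for $|y|\le\sqrt j$ (\cite[\S8.22]{Sz}), which gives (i) for $d=1$. In general, split the multi-indices $\alpha$ of length $n$ into $d$ classes, with $\alpha_i\ge n/d$ in the $i$-th. On that class, orthogonality in the other variables gives $\|\langle x_i\rangle^{-1}\sum c_\alpha h_\alpha\|^2=\sum|c_\alpha|^2\|\langle y\rangle^{-1}h_{\alpha_i}\|^2$, and (i) follows.

For (ii) we argue as in \cite{Z}. The $k$-fold commutator of $\Lambda^2$ with $V$ is a combination of terms $(\partial^\alpha V)x^\beta\partial^\gamma$ with $|\alpha|\le2k$ and $|\beta|+|\gamma|\le k$. Thus $|\om_n^2-\om_{n'}^2|^k\|\Pi_nV\Pi_{n'}\|\le C_k\|V\|_{C^{2k}}\om_{n'}^k$.
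\end{proof}

\begin{lem}\label{smooth}
If $w(t)$ has its frequencies $\om_n$ in $[\lambda,4\lambda]$, then for every interval $I$
\[
\int_I\|\jx^{-1}w\|^2dt\le C\Big(\frac1\lambda+\frac1{|I|}\Big)\int_I\big(\|w\|^2+\|(i\partial_t-\Lambda)w\|_1^2\big)dt .
\]
\end{lem}

\begin{proof}
These frequencies are $c/\lambda$ apart. Majorize $\mathbf 1_{[-1,1]}$ by a nonnegative Schwartz function with compactly supported Fourier transform. For $f$ with such frequencies, this gives
\[
\int_{-\lambda}^\lambda\|\jx^{-1}e^{-it\Lambda}f\|^2dt\le C\lambda\sum_n\|\jx^{-1}\Pi_nf\|^2\le C\|f\|^2 .
\]
Cut $I$ into intervals of length comparable to $\min(\lambda,|I|)$ and at most $\lambda$. On each of them apply Duhamel's formula, and average over the choice of initial time.
\end{proof}

\section{Long time stability}

\subsection{Arithmetic bounds}

For a finitely supported sequence of integers $k$ we write $k\cdot\om=\sum k_n\om_n$ and $|k|=\sum|k_n|$.

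\begin{lem}\label{dio}
For every $q$ there is $a$ with the following property. Let $H\ge2$, and let $k\ne0$ have at most $q$ nonzero entries, for which $|k_n|,\om_n\le H$. Then $\dz{p(k\cdot\om)^2}\ge H^{-a}$ for all integers $1\le p\le H$. In particular $|k\cdot\om|\ge H^{-a}$.
\end{lem}

\begin{proof}
The number $X=m^2$ is transcendental and the $\om_n^2$ are distinct primes of $\Q[X]$. So the $\om_n$ are linearly independent over $\Q(X)$, and all changes of their signs extend to automorphisms over $\Q(X)$. The number $(k\cdot\om)^2$ is irrational: this is clear if $k$ has one nonzero entry, and otherwise changing one sign changes its value. Let $p'$ be the integer nearest to $p(k\cdot\om)^2$. The product of $p(k\cdot\om)^2-p'$ over all sign changes is a nonzero element of $\Z[X]$, of degree at most $2^q$ and height at most $H^C$. Each factor is at most $H^C$, and we conclude by admissibility.
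\end{proof}

The next result provides the cuts. It allows the low frequencies to be perturbed, since the nonlinearity shifts them by amounts that depend on the data.

\begin{pro}\label{cut}
For every $q$ there is $a\ge10$ such that the following holds for large $N$. Let real numbers $\tilde\om_n$ with $|\tilde\om_n-\om_n|\le N^{-a}$ be given for $\om_n\le N$, and let $\mu\ge N^a$. There is $A\subset\N$ such that $\Pi_{>\mu}\le\Pi_A\le\Pi_{>(1-1/N)\mu}$ and
\begin{equation}\label{sep}
|\om_n-\om_{n'}-k\cdot\tilde\om|>N^{-a}/\mu\qquad(n\in A,\ n'\notin A,\ |k|\le q).
\end{equation}
\end{pro}

\begin{proof}
There are at most $N^{3q}$ vectors $k$. Put $M=N^{6q+3}$ and $\eta=N^{-a}$, with $a\ge6q+4$ to be chosen. Say that two distinct integers are linked if the inequality in \eqref{sep} fails for some $k$. Their frequencies then differ by less than $2qN$.

Let $\om_n\in[\mu-M,\mu]$. If $\om_{n'}=\om_n+\Omega+O(\eta/\mu)$ with $\Omega=k\cdot\tilde\om$, squaring gives
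\begin{equation}\label{link}
\dz{\om_n\Omega+\Omega^2/2}\le C\eta .
\end{equation}
Call $n$ double if it is linked to two different integers. Since the gaps are of order $1/\mu$, the corresponding vectors $k_1,k_2$ are distinct and nonzero. They are not parallel. Indeed, if $k_i=p_ik$ with integers $|p_i|\le q$, eliminating $\om_n$ from the two relations \eqref{link} gives $\dz{p_1p_2(p_1-p_2)(k\cdot\om)^2}\le CN\eta$. This contradicts Lemma \ref{dio} if $a$ is large.

Suppose $n$ and $\tilde n$ are double with the same $(k_1,k_2)$. Then $(\om_n-\om_{\tilde n})\,k_i\cdot\tilde\om=p_i+O(\eta)$ with integers $|p_i|\le CMN$, whence $|(p_1k_2-p_2k_1)\cdot\om|\le CMN\eta$. For large $a$, Lemma \ref{dio} gives first $p_1=p_2=0$, and then $|\om_n-\om_{\tilde n}|\le1$.

The double frequencies therefore lie in $N^{6q}$ intervals of length $2$, and some interval $[\mu'-2qN,\mu'+2qN]\subset[\mu-M,\mu]$ contains none. Let $A$ consist of the $n$ with $\om_n>\mu'$ and of the integers linked to them. An element of $A$ with $\om_n\le\mu'$ lies in that interval, so it has only one link, which leads into $A$. No link leaves $A$.
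\end{proof}

\subsection{Rewriting of the equation}

Set $u=2^{-1/2}(\Lambda^{1/2}v+i\Lambda^{-1/2}\partial_tv)$, so that
\begin{equation}\label{eq}
i\dot u=\Lambda u-(2\Lambda)^{-1/2}F(v),\qquad v=v(u)=(2\Lambda)^{-1/2}(u+\bar u).
\end{equation}
As $\mathcal N_s=\sqrt2\|u\|_{s+1/2}$, we rename $s+\frac12$ as $s$ and work with $\|u\|_s$. We fix an integer $R\ge10\kappa'$, independent of $s$, and denote by $F_R$ the Taylor polynomial of $F$ of degree $R$. Polynomials on $\mathcal E_N$ are polynomials in the variable and its conjugate.

\begin{pro}\label{nf}
There is $a_0$ such that for all large $N$ there are polynomial maps $\Phi,\Psi:\mathcal E_N\to\mathcal E_N$ of degree at most $R$, tangent to the identity, and a real polynomial $Z$ of degree at most $R+1$, with these properties.
\begin{itemize}
\item[\rm(a)] $Z$ is invariant under $z\mapsto\sum e^{i\vartheta_n}\Pi_nz$ and has no term of degree below $\kappa'+2$. If $\kappa\ge2$, its part $Z_0$ of degree $\kappa'+2$ is the average over $\vartheta$ of $-\frac{F^{(\kappa'+1)}(0)}{(\kappa'+2)!}\int v(z)^{\kappa'+2}dx$.
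\item[\rm(b)] Let $X(y)=-i\Lambda y+i\Pi_{\le N}(2\Lambda)^{-1/2}F_R(v(y))$ and $Y(z)=-i\Lambda z-i\partial_{\bar z}Z$. Then $D\Phi\cdot X-Y\circ\Phi$ and $\Psi\circ\Phi-\mathrm{id}$ have no term of degree at most $R$.
\item[\rm(c)] For every $\sigma\ge d$, the homogeneous parts of $\Phi,\Psi,\partial_{\bar z}Z$, viewed as multilinear maps on $\sH^\sigma$, have norm at most $C_\sigma N^{a_0}$.
\item[\rm(d)] $\Phi$ and $\Psi$ commute with $O(d)$, and $Z$ is $O(d)$-invariant.
\end{itemize}
\end{pro}

\begin{proof}
This is Birkhoff's construction for the Hamiltonian field $X$, whose homogeneous parts satisfy (c) by \eqref{moser}. For $p=\kappa+2,\dots,R+1$, expand the term of degree $p$ of the current Hamiltonian in the characters $e^{ik\cdot\vartheta}$ of the torus in (a). At most $(3N^2)^p$ of them occur. Each component is a weighted average of translates of that term, and the torus acts isometrically on every $\sH^\sigma$. So the vector field of a component is no larger than that of the whole term. Keep the component $k=0$ and divide the others by $ik\cdot\om$, which costs a fixed power of $N$ by Lemma \ref{dio}. The flow of the resulting Hamiltonian removes them. The new terms are iterated brackets, whose multilinear norms are bounded by products of the previous ones.

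Let $\Phi$ and $\Psi$ be the Taylor polynomials of the composed transformation and of its inverse. All steps commute with $O(d)$. Only even degrees have an invariant part, and the new terms have degree at least $2\kappa+2$, which exceeds $\kappa'+2$ when $\kappa\ge2$.
\end{proof}

From now on
\[
N=\e^{-4R/s},\qquad\text{so that}\qquad\|\Pi_{>N}u\|_d\le\e^{2R}\|u\|_s\quad(s\ge2d).
\]
Constants may depend on $s$, but the exponents $a,a_0$ do not. By taking $s$ large we may therefore make any fixed power of $N$ smaller than any prescribed negative power of $\e$. We do this without further mention, and then take $\e$ small. The symbol $O(\e^\infty)$ means $O(\e^k)$ for all $k$, with $s$ fixed.

Let $u$ solve \eqref{eq} with $\|u\|_\sigma\le C\e$, where $\sigma=d$ or $s$. Put $y=\Pi_{\le N}u$ and $z=\Phi(y)$. Proposition \ref{nf} and \eqref{moser} give
\begin{equation}\label{z}
\begin{gathered}
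\|z-y\|_\sigma\le\e^{3/2},\qquad\|y-\Psi(z)\|_\sigma\le\e^R,\\
\dot z=Y(z)+e_1+e_2,\qquad\|e_1\|_\sigma\le\e^R,\qquad\|e_2\|_d\le\|\Pi_{>N}u\|_d .
\end{gathered}
\end{equation}
Here $e_1$ collects the terms of order greater than $R$, and $e_2$ comes from $F(v(u))-F(v(y))$. The same holds with $N$ replaced by a fixed power of $N$. By (a), the field $Y$ conserves every $\|\Pi_nz\|$.

At high frequencies the equation is essentially linear.

\begin{lem}\label{lin}
Let $\|u\|_s\le\e^{-1}$, and let $\tilde u\in\mathcal E_N$ satisfy $\|\tilde u\|_s\le C\e$ and $\|u-\tilde u\|_d\le\e^{R/2}$. Put $V=F_R'(v(\tilde u))$. Then
\[
F(v)=Vv+h,\qquad\|\Pi_{>N^2}h\|_{s+1/2}\le C\e^{R/2-1}.
\]
Moreover, for every real $\sigma$, the matrix $(\|\Pi_nV\Pi_{n'}\|)$ restricted to the \emph{far} pairs $|\om_n-\om_{n'}|>N^4$ has norm $O(\e^\infty)$ from $\ell^2$ with weight $\om^{\sigma+1}$ to $\ell^2$ with weight $\om^\sigma$.
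\end{lem}

\begin{proof}
With $\tilde v=v(\tilde u)$,
\[
h=(F-F_R)(v)+\sum_{j\ge2}\frac1{j!}F_R^{(j)}(\tilde v)(v-\tilde v)^j+\big(F_R(\tilde v)-V\tilde v\big).
\]
The first two terms are estimated by \eqref{moser}. The last one is $O(N^k)$ in $\sH^{s+1/2+k}$ for every $k$, so its part above $N^2$ is $O(N^{-k})$ in $\sH^{s+1/2}$. Likewise $\|V\|_{C^{2k}}\le C_kN^{2k}$, so by Lemma \ref{proj} a far entry is at most $C_k|\om_n-\om_{n'}|^{-k/2}$. A unit interval near $\lambda$ contains $O(\lambda)$ frequencies, and Schur's test concludes.
\end{proof}

Under these assumptions \eqref{eq} reads
\begin{equation}\label{lineq}
i\dot u=\Lambda u-B(u+\bar u)+f,\qquad B=(2\Lambda)^{-1/2}V(2\Lambda)^{-1/2},\qquad\|\Pi_{>N^2}f\|_s\le C\e^{R/2-1}.
\end{equation}
This remains true if $B$ is replaced by the operator $B^\flat$ obtained by deleting its far blocks.

\subsection{Energy control and proof of Theorem \ref{main1}}

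Let $T=\e^{-r}$ and $R\ge10(r+\kappa')$. Assume that $\|u(0)\|_s\le\e$ and that $\|u\|_s\le2\e$ on $[0,t_1]$, where $t_1\le T$. By continuity and time reversal it suffices to prove $\|u(t_1)\|_s^2\le3\e^2$. We speak of the \emph{simple case} if $d=1$ or the data are radial.

\begin{lem}\label{band}
There is a function $\tilde z:\R\to\mathcal E_N$, with $\|\tilde z\|_s+N^{-1}\|\partial_t\tilde z\|_s\le C\e$, such that $\tilde u=\Psi(\tilde z)$ satisfies the assumptions of Lemma \ref{lin} on $[0,t_1]$. The Fourier transform in time of $e^{it\tilde\om_n}\Pi_n\tilde z$ is supported in $[-\delta,\delta]$, where $|\tilde\om_n-\om_n|\le\e$, $\delta=0$ in the simple case, and $\delta=\e^{\kappa'}N^{a_0+1}$ otherwise.
\end{lem}

\begin{proof}
By \eqref{z}, $z$ solves $\dot z=Y(z)$ up to $O(\e^R)$ in $\sH^d$. It is enough to achieve $\|z-\tilde z\|_d\le\e^{2R/3}$.

In the simple case each $\Pi_nz$ lies in a fixed complex line. There $Z$ is a polynomial in the $I_n=\|\Pi_nz\|^2$, with coefficients bounded by a fixed power of $N$, and $\Pi_nY=-i(\om_n+\partial_{I_n}Z)\Pi_nz$. The $I_n$ vary by $O(T\e^{R+1})$. Take for $\tilde z$ the exact solution with initial value $z(0)$. Then $\|z-\tilde z\|_d\le CT^2\e^R$.

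In general take $\tilde\om=\om$ and $\zeta=e^{it\Lambda}z$. Then $\zeta$ solves $i\dot\zeta=\partial_{\bar\zeta}Z$ up to $O(\e^R)$, and we extend it outside $[0,t_1]$ by exact solutions. On the relevant ball this field has Lipschitz constant $O(\delta_0)$, where $\delta_0=\delta/N$. During a time $1/\delta_0$ on either side of any $t$, the curve $\zeta$ stays within $C\e^{R-\kappa'}$ of an exact solution, whose $k$-th derivative is $O(\delta_0^k)$. If $p_k$ is the Taylor polynomial of degree $k-1$ of that solution, then
\[
\|\zeta(t+h)-p_k(h)\|_d\le C\e^{R-\kappa'}+C_k|\delta_0h|^k\qquad(h\in\R).
\]
Convolve $\zeta$ with $\delta\psi(\delta\,\cdot)$, where $\hat\psi\in C_0^\infty(-1,1)$ equals $1$ near $0$. This changes $\zeta$ by $O(\e^{R-\kappa'}+N^{-k})$ for every $k$. Let $\tilde z$ be $e^{-it\Lambda}$ times this convolution.
\end{proof}

Apply Proposition \ref{cut} with $q=R^3$. Set $\lambda_0=N^a$, and let $\lambda_1=T$ in the simple case, $\lambda_1=N^{-a}/(2q\delta)$ otherwise. We treat in turn the frequencies between $\lambda_0$ and $\lambda_1$, below $\lambda_0$, and above $\lambda_1$.

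\begin{pro}\label{mid}
For $\lambda_0\le\mu\le\lambda_1$ one has
$\|\Pi_{>\mu}u(t_1)\|^2\le\|\Pi_{>(1-1/N)\mu}u(0)\|^2+C\e^{5/2}\mu^{-2s}$.
\end{pro}

\begin{proof}
Let $A$ be the set of Proposition \ref{cut}, $w=\Pi_{>\mu/2}u$ and $U=(w,\bar w)$. With $b=\Pi_{>\mu/2}B^\flat\Pi_{>\mu/2}$, equation \eqref{lineq} gives
\[
i\dot U=(L+K(t))U+f_1+f_2,\qquad
L=\begin{pmatrix}\Lambda&0\\0&-\Lambda\end{pmatrix},\quad K=\begin{pmatrix}-b&-b\\b&b\end{pmatrix}.
\]
Here $\|f_1\|\le C\e^{R/2-1}\mu^{-s}$, the frequencies of $f_2$ are at most $\mu/2+N^4$, and $\|K\|\le C\e/\mu$. If $J=\mathrm{diag}(1,-1)$, then $J(L+K)$ is self-adjoint.

Let $P_0=\mathrm{diag}(\Pi_A,0)$. The words diagonal and off-diagonal refer to the splitting defined by $P_0$. Starting from $S_0=I$, define for $1\le j\le R$
\[
G_j=KS_{j-1}-\sum_{l=1}^{j-1}S_lD_{j-l},\qquad D_j=G_j^{\rm diag},\qquad i\dot S_j-[L,S_j]=G_j^{\rm off}.
\]
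The last equation is solved as follows. The potential $V$ is a polynomial of degree at most $R^2$ in $\tilde z$. By induction, the time spectrum of $G_j$ lies within $q\delta$ of $\{k\cdot\tilde\om:|k|\le q\}$. By \eqref{sep}, it is at distance at least $g=N^{-a}/(2\mu)$ from every difference of eigenvalues of $L$ that occurs in an off-diagonal block. (For blocks between the two components this is clear, as the difference exceeds $\mu$ in modulus.) Choose $\phi$ with $\|\phi\|_{L^1}\le C/g$ and $\int\phi(h)e^{ih\xi}dh=1/\xi$ for $|\xi|\ge g/2$. Then
\[
S_j(t)=\int\phi(h)e^{-ihL}G_j^{\rm off}(t-h)e^{ihL}dh
\]
is an off-diagonal solution, and its time spectrum is contained in that of $G_j$. Since $\|K\|/g\le\e^{1/2}$, we get $\|S_j\|\le C\e^{j/2}$ and $\|D_j\|\le Cg\e^{j/2}$.

With $S=\sum S_j$ and $D=\sum D_j$ we have $i\dot S=(L+K)S-S(L+D)+E$, where $\|E\|\le C\e^{R/2}$. Since $L+D$ commutes with $P_0$, the operator $P=SP_0S^{-1}$ satisfies
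\[
i\dot P=[L+K,P]+[ES^{-1},P],\qquad\|P-P_0\|\le C\e^{1/2}.
\]
For $j\ge1$, $S_j$ is off-diagonal and moves frequencies by at most $jN^4$. So its rows and columns vanish at frequencies up to $\mu/2+N^4$, and the same is true of $P$. The term $f_2$ thus drops out of the derivative of $\langle JPU,U\rangle$. Using $\|U\|\le C\e\mu^{-s}$ we obtain
\[
\Big|\frac d{dt}\langle JPU,U\rangle\Big|\le C\|E\|\|U\|^2+C\|f_1\|\|U\|\le C\e^{R/2}\mu^{-2s}.
\]
Finally $\langle JPU,U\rangle=\|\Pi_Au\|^2+O(\e^{5/2}\mu^{-2s})$, and $T\e^{R/2}\le\e^3$.
\end{proof}

Define
\[
M_\lambda(u)=\sum_n\min(\om_n,\lambda)^{2s}\|\Pi_nu\|^2=\int_0^\lambda2s\mu^{2s-1}\|\Pi_{>\mu}u\|^2d\mu .
\]
The norm $M_{\lambda_0}^{1/2}$ is conserved by $Y$, and is bounded both by $\|\cdot\|_s$ and by $\lambda_0^s\|\cdot\|_d$. Use \eqref{z} with $\sigma=s$ and with $N'=N^{2a+1}$ in place of $N$. Since $\lambda_0^s\|\Pi_{>N'}u\|_d\le\e^{2R}$, this norm of $u$ varies by $O(\e^{3/2}+T\e^R)$. Integrating Proposition \ref{mid} over $[\lambda_0,\lambda_1]$, we conclude that
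\begin{equation}\label{low}
M_{\lambda_1}(u(t_1))\le M_{\lambda_1}(u(0))+C\e^2\big(N^{-1}+\e^{1/2}\log\lambda_1\big).
\end{equation}

For the remaining frequencies put
\[
M'(u)=\int_{\lambda_1}^\infty(2s-1)\mu^{2s-2}\|\Pi_{>\mu}u\|_{1/2}^2\,d\mu
=\sum_{\om_n>\lambda_1}(\om_n^{2s}-\lambda_1^{2s-1}\om_n)\|\Pi_nu\|^2 .
\]

\begin{pro}\label{high}
One has $M'(u(t_1))\le M'(u(0))+C\e^3+C\e^{2+\kappa}N^4(1+T\lambda_1^{-3})$.
\end{pro}

\begin{proof}
Let $w=\Pi_{>\mu}v$ and $E_\mu=\frac12(\|\dot w\|^2+\|w\|_1^2-\langle Vw,w\rangle)=(1+O(\e))\|\Pi_{>\mu}u\|_{1/2}^2$. By Lemma \ref{lin},
\[
\dot E_\mu=\langle h,\dot w\rangle+\langle V\Pi_{\le\mu}v,\dot w\rangle-\tfrac12\langle\dot Vw,w\rangle .
\]
We integrate over $[0,t_1]$, and against $\mu^{2s-2}d\mu$ over $[\lambda_1,\infty)$. The first term, and the far pairs in the second, contribute $O(T\e^{R/2})$. For the other terms we use
\[
\|\jx^2V\|_{L^\infty}+N^{-1}\|\jx^2\dot V\|_{L^\infty}\le C\e^\kappa,\qquad\|(i\partial_t-\Lambda)u\|_{s+1}\le C\e .
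\]

Let $\chi_\mu$ be the projector on $|\om_n-\mu|\le N^4$. By Lemma \ref{smooth}, the time integral of the part of the second term in which both frequencies lie in this window is at most
\[
C\e^\kappa\Big(\frac1\mu+\frac1{t_1}\Big)\int_0^{t_1}\big(\|\chi_\mu u\|^2+\|\chi_\mu(i\partial_t-\Lambda)u\|_1^2\big)dt .
\]
Since $\int_{\lambda_1}^\infty\mu^{2s-2}\|\chi_\mu f\|^2d\mu\le CN^4\lambda_1^{-2}\|f\|_s^2$, it contributes $C\e^{2+\kappa}N^4\lambda_1^{-2}(1+t_1/\lambda_1)$.

Lemma \ref{smooth}, applied to the dyadic pieces of $\Lambda^{-1/2}\Pi_{>\mu}u$, gives
$\int_0^{t_1}\|\jx^{-1}w\|^2dt\le C\e^2\mu^{-2s-1}(1+t_1/\mu)$. So the third term contributes $C\e^{2+\kappa}N\lambda_1^{-2}(1+t_1/\lambda_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For large $s$, $\e^\kappa N^4(1+T\lambda_1^{-3})$ tends to $0$ with $\e$. This is clear in the simple case. Otherwise it follows from $r<\kappa+3\kappa'$, because $\lambda_1\ge\e^{-\kappa'}N^{-a-a_0-2}$. Now $\frac34\|u\|_s^2\le M_{\lambda_1}(u)+M'(u)\le\|u\|_s^2$. By \eqref{low} and Proposition \ref{high}, $\|u(t_1)\|_s^2\le(\frac43+o(1))\e^2$, which closes the bootstrap.
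\end{proof}

\section{Optimality in dimension two}

In this section the assumptions of Theorem \ref{main2} hold. We may suppose $r<5\kappa'$. We fix $R=100\kappa'$ and $T=\e^{-r}$.

\subsection{A homoclinic loop of the resonant system}

Let $\ell$ be odd. We consider only functions invariant under the rotation of angle $2\pi/\ell$. Write $\theta$ for the polar angle and $\rho=|x|^2$. In this class the eigenspace of index $n_0=0$ is spanned by $\varphi_0=\pi^{-1/2}e^{-\rho/2}$. For $j<\ell$, the eigenspace of index $\ell+2j$ is spanned by $\psi_je^{\pm i\ell\theta}$, where
\[
\psi_j=\Big(\frac{j!}{\pi(j+\ell)!}\Big)^{1/2}\rho^{\ell/2}L_j^{(\ell)}(\rho)e^{-\rho/2}
\]
and $L_j^{(\ell)}$ is the Laguerre polynomial. Given distinct $j_1,j_2,j_3<\ell$, put $n_i=\ell+2j_i$, and let $\mathcal A\simeq\mathbb C^7$ be the space of functions
\[
\zeta=\zeta_0\varphi_0+\sum_{i=1}^3\psi_{j_i}(a_ie^{i\ell\theta}+b_ie^{-i\ell\theta}).
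\]
The flow of $Z$ preserves $\mathcal A$. By Proposition \ref{nf} it commutes with the torus $\mathbb T^5$ of elements $g=(\vartheta_0,\dots,\vartheta_3,\alpha)$, which act by
\[
\zeta_0\mapsto e^{i\vartheta_0}\zeta_0,\qquad(a_i,b_i)\mapsto e^{i\vartheta_i}(e^{i\alpha}a_i,b_i).
\]
Indeed, the rotation of the plane by an angle $\beta$ is given by $\vartheta_0=0$, $\vartheta_i=-\ell\beta$, $\alpha=2\ell\beta$. Let $J_0=|\zeta_0|^2$ and $J_i=|a_i|^2+|b_i|^2$. Define unit vectors $\bs_i=(\bs_i^\perp,y_i)\in\mathbb C\times\R$ by $J_i\bs_i=(2a_i\bar b_i,|a_i|^2-|b_i|^2)$. The four $J_i$, the sum $\sum J_iy_i$ and the energy are first integrals. Fixing them and dividing by $\mathbb T^5$ leaves a flow in dimension three, the \emph{reduced flow}.

With $p=\kappa'/2+1$, the polynomial $Z_0$ is a nonzero multiple of
\[
\sum_{|\beta|=p}(\beta!)^{-2}\int\prod_{i=0}^3\big(|\Pi_{n_i}\zeta|^2/\om_{n_i}\big)^{\beta_i}dx ,
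\]
and $|\Pi_{n_i}\zeta|^2=J_i\psi_{j_i}^2(1+\mathrm{Re}(\bs_i^\perp e^{2i\ell\theta}))$ for $i\ge1$. So, up to a function of the $J_i$, $Z_0$ equals $cJ_0^{p-2}(H+O(J_0^{-1}))$ with $c\ne0$ and
\[
H=\frac12\sum_{i,k=1}^3\Gamma_{ik}J_iJ_k\,\bs_i^\perp\cdot\bs_k^\perp,\qquad
\Gamma_{ik}=\frac{(2-\delta_{ik})I_{ik}}{\om_{n_i}\om_{n_k}},\qquad
I_{ik}=\int\psi_{j_i}^2\psi_{j_k}^2e^{-(p-2)\rho}dx .
\]
The remainder comes from $\beta_0\le p-3$, and is absent in the cubic case. After a linear change of time, the flow of $H$ is
\begin{equation}\label{spin}
\dot\bs_i=\bB_i\times\bs_i,\qquad\bB_i=\sum_k\Gamma_{ik}J_k(\bs_k^\perp,0).
\end{equation}
We set
\[
\bar\Gamma=\frac{\Gamma_{11}+\Gamma_{22}}2,\qquad\Theta=\pi+\frac{\pi(\Gamma_{11}-\Gamma_{22})}{2(\bar\Gamma^2-\Gamma_{12}^2)^{1/2}} .
\]

\begin{lem}\label{modes}
For any $C_0$ one can choose $\ell,j_1,j_2,j_3$ so that
\begin{equation}\label{cond}
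\Gamma_{12}<0.95\,\bar\Gamma,\qquad C_0(\Gamma_{13}+\Gamma_{23})<(\bar\Gamma\Gamma_{12})^{1/2}|\sin\Theta| .
\end{equation}
Then $\Gamma_{13}\ne\Gamma_{23}$ and $\Theta/\pi$ is irrational.
\end{lem}

\begin{proof}
The conditions are invariant under a common scaling of the $\Gamma_{ik}$. We fix the $j_i$ and let $\ell\to\infty$, so that the ratios of $\om_{n_1},\om_{n_2},\om_{n_3}$ tend to $1$. Up to a common factor, $I_{ik}$ is the expectation of $(\psi_{j_i}\psi_{j_k}/\psi_0^2)^2$ for the Gamma law with density proportional to $\rho^{2\ell}e^{-p\rho}$.

If $p=2$, put $\rho=\ell+\sqrt{2\ell}\,y$. The law of $y$ converges, with all moments, to a multiple of $h_0^4dy$, and the polynomial $\psi_j/\psi_0$ converges to $\pm h_j/h_0$. So $I_{ik}$ is asymptotically proportional to $\int h_{j_i}^2h_{j_k}^2dy$. For $j_1=0$ and $j_2=2$ the limit is
\[
(\Gamma_{11},\Gamma_{22},\Gamma_{12})=(1,\tfrac{41}{64},\tfrac34),\qquad\Gamma_{12}/\bar\Gamma=\tfrac{32}{35},\qquad\Theta=\pi(1+23/\sqrt{1809}).
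\]
By Lemma \ref{proj}(i), the limits of $\Gamma_{13},\Gamma_{23}$ are as small as we wish if $j_3$ is large.

If $p>2$, then $\rho/\ell\to2/p<1$, and $\ell^{-j}\psi_j^2/\psi_0^2$ converges as a polynomial in $\rho/\ell$ to $(1-\rho/\ell)^{2j}/j!$. So $\Gamma_{ik}\sim(2-\delta_{ik})c_ic_k$, with $c_i$ of order $\ell^{j_i}$ up to a common factor. Take $(j_1,j_2,j_3)=(3,2,0)$ and normalize $c_1=1$. Then
\[
(\Theta/\pi-1)^{-2}-1=\frac{4(\Gamma_{11}\Gamma_{22}-\Gamma_{12}^2)}{(\Gamma_{11}-\Gamma_{22})^2}\sim-12c_2^2 .
\]
The right side of the second inequality in \eqref{cond} is thus of order $\ell^{-5/2}$, and the left side is $O(\ell^{-3})$. The first inequality is clear.

Finally, the $\pi I_{ik}$ are positive rationals and $X=\om_{n_2}^2/\om_{n_1}^2$ is transcendental. Hence $\Gamma_{13}\ne\Gamma_{23}$. Also
\[
(\Theta/\pi-1)^2=\frac{(I_{11}X-I_{22})^2}{(I_{11}X+I_{22})^2-16I_{12}^2X}
\]
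is the value at $X$ of a rational function over $\Q$ that tends to $1$ at infinity. It is therefore transcendental or equal to $1$, and the latter is excluded by $\sin\Theta\ne0$.
\end{proof}

We use two standard facts. First, consider a compact invariant manifold on which a flow is isometric and whose normal directions are hyperbolic. It persists under smooth perturbation, together with its strong stable and unstable fibres, which depend in a $C^2$ way on the base point and the parameter \cite{Fe}. Second, a hyperbolic periodic orbit together with a transverse homoclinic orbit is a hyperbolic set, and persists under small smooth perturbation, with uniform exponential rates \cite{Pa}.

\begin{pro}\label{loop}
For suitable $\mathcal A$ and suitable values of the first integrals, the reduced flow of $Z_0$ has a hyperbolic periodic orbit and a transverse homoclinic orbit to it. Along them the torus acts freely and the first integrals are independent. They have lifts $\zeta_{\rm p},\zeta_{\rm h}$ such that, for some $\tau_{\rm p}>0$, $\tau_{\rm h}\in\R$ and $g_{\rm p},g_{\rm h}\in\mathbb T^5$,
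\[
\zeta_{\rm p}(\tau+\tau_{\rm p})=g_{\rm p}\zeta_{\rm p}(\tau),\qquad
\zeta_{\rm h}(\tau)-\zeta_{\rm p}(\tau)\xrightarrow[\tau\to-\infty]{}0,\qquad
\zeta_{\rm h}(\tau+\tau_{\rm h})-g_{\rm h}\zeta_{\rm p}(\tau)\xrightarrow[\tau\to+\infty]{}0
\]
exponentially fast. Moreover:
\begin{itemize}
\item[\rm(a)] $k\alpha(g_{\rm h})\notin2\pi\Z$ for $1\le k\le2R^2$;
\item[\rm(b)] the value of $|a_1b_1|$ at $\zeta_{\rm h}(0)$ is smaller than its minimum on $\zeta_{\rm p}$.
\end{itemize}
\end{pro}

\begin{proof}
The conclusions are stable under perturbation and time reversal. Taking $J_0$ large at the end, it suffices to prove them for \eqref{spin}. Let $J_1=J_2=1$, $J_3=\delta$ and $\sum J_iy_i=0$. Write $\phi_i=\arg\bs_i^\perp$ for $i=1,2$. On the quotient by rotations we use the coordinates $y=y_2$, $\phi=\phi_1-\phi_2$ and $\bs\in\mathbb S^2$, the vector $\bs_3$ rotated by $-\phi_1$. The system is smooth in $\delta$ down to $\delta=0$.

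\emph{The case $\delta=0$.} The first two vectors obey
\[
\dot y=-\Gamma_{12}(1-y^2)\sin\phi,\qquad\dot\phi=2y(\bar\Gamma+\Gamma_{12}\cos\phi),\qquad\dot\phi_1=y(\Gamma_{11}+\Gamma_{12}\cos\phi).
\]
The point $(y,\phi)=(0,\pi)$ is a saddle. It has the separatrix
\[
y^2(\bar\Gamma+\Gamma_{12}\cos\phi)=\Gamma_{12}(1+\cos\phi),\qquad0<y<1,\quad|\phi|<\pi,
\]
which we parametrize so that $\phi(0)=0$. Integrating $d\phi_1/d\phi$ shows that $\phi_1$ increases by $\Theta$ along it. By the first inequality in \eqref{cond} we have there, with absolute constants,
\[
\dot\phi\ge c(\bar\Gamma\Gamma_{12})^{1/2}(\pi-|\phi|),\qquad|\bs_i^\perp(\tau)-\bs_i^\perp(\pm\infty)|\le C(\pi-|\phi|)\quad(\pm\tau\ge0,\ i=1,2).
\]
The field $\bB_3$ tends to $(\Gamma_{13}-\Gamma_{23})\bs_1(\pm\infty)$. Let $\be_\pm$ be the solutions of $\dot\be=\bB_3\times\be$ that tend to $\bs_1(\pm\infty)$ as $\tau\to\pm\infty$. This equation generates rotations, so
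\[
\sum_\pm|\be_\pm(0)-\bs_1(\pm\infty)|\le\sum_\pm\int_{\pm\tau>0}|\bB_3-\bB_3(\pm\infty)|\,d\tau\le\frac{C_0(\Gamma_{13}+\Gamma_{23})}{(\bar\Gamma\Gamma_{12})^{1/2}}
\]
with an absolute constant $C_0$. Apply Lemma \ref{modes} with this constant. As $|\bs_1(+\infty)\times\bs_1(-\infty)|=|\sin\Theta|$, the vectors $\be_+(0)$ and $\be_-(0)$ are not parallel.

\emph{Small $\delta>0$.} For $\delta=0$ the sphere $\{(0,\pi)\}\times\mathbb S^2$ is normally hyperbolic, and it rotates about $\be=(1,0,0)$ with nonzero speed $\Gamma_{13}-\Gamma_{23}$. It persists as a sphere $\Sigma_\delta$. The energy of the first two vectors, as a function of $(y_1,y_2,\phi)$, is critical at $(0,0,\pi)$. Call $H_0$ its value there. Then $(H-H_0)/\delta$, restricted to $\Sigma_\delta$, tends in $C^1$ to $(\Gamma_{13}-\Gamma_{23})\,\bs\cdot\be$. So $\Sigma_\delta\cap\{H=H_0\}$ is a periodic orbit close to the great circle $\bs\cdot\be=0$, and it is hyperbolic in its energy level.

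Near the separatrix, the section $\phi=0$ of this level is a graph over $\mathbb S^2$. The unstable and stable manifolds of the periodic orbit are the unions of the strong fibres over it. Normalize $\phi_1(0)=0$. As $\delta\to0$, the traces of these manifolds on the section converge in $C^1$ to the great circles orthogonal to $\be_-(0)$ and $\be_+(0)$. Two distinct great circles meet transversally, which gives the homoclinic orbit.

The lifts are obtained by integrating the phases, with $|\tau_{\rm h}|\le\tau_{\rm p}$. The $\alpha$-component of a displacement is the increment of $\phi_1$. Since $\dot\phi_1$ vanishes on $\Sigma_0$ and the exponential rates are uniform, $\alpha(g_{\rm h})\to\Theta$ as $\delta\to0$. This gives (a) for small $\delta$. Property (b) follows from $2|a_1b_1|=(1-y_1^2)^{1/2}$.
\end{proof}

\subsection{Orbits with freely chosen signs}

We substitute $z(t)=\e e^{-it\Lambda}\zeta(\e^{\kappa'}t)$ in $\dot z=Y(z)$. On $\mathcal A$ this gives
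\begin{equation}\label{slow}
i\partial_\tau\zeta=\partial_{\bar\zeta}Z_\e,\qquad Z_\e(\zeta)=\e^{-\kappa'-2}Z(\e\zeta).
\end{equation}
The coefficients of $Z_\e-Z_0$ are $O(\e^{1/2})$. So Proposition \ref{loop} holds for $Z_\e$, uniformly in small $\e$, and we use its notation for $Z_\e$.

By Dirichlet's principle and (a), there is an integer $M$ with $\log^2\e\le M\le C\log^2\e$ such that $g=g_{\rm p}^{3M}g_{\rm h}$ satisfies
\begin{equation}\label{rot}
\dz{k\alpha(g)/2\pi}\ge c\qquad(1\le k\le2R^2).
\end{equation}
On $[0,P_0]$, where $P_0=3M\tau_{\rm p}+\tau_{\rm h}$, consider an early and a late homoclinic excursion:
\[
\zeta^+(\tau)=g_{\rm p}^M\zeta_{\rm h}(\tau-M\tau_{\rm p}),\qquad\zeta^-(\tau)=g_{\rm p}^{2M}\zeta_{\rm h}(\tau-2M\tau_{\rm p}).
\]
The torus is commutative, so both have the same behaviour at the ends: up to $O(e^{-cM})=O(\e^\infty)$ with all derivatives, they equal $\zeta_{\rm p}(\tau)$ near $0$ and $g\zeta_{\rm p}(\tau-P_0)$ near $P_0$. We modify them by $O(\e^\infty)$ so that these equalities are exact. For any sequence of signs $\sigma=(\sigma_l)_{l\ge0}$, the formula
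\[
\zeta^\sigma(lP_0+\tau)=g^l\zeta^{\sigma_l}(\tau),\qquad0\le\tau\le P_0,
\]
then defines a smooth curve that solves \eqref{slow} up to $O(\e^\infty)$.

\begin{lem}\label{shadow}
Let $T_0=\e^{\kappa'}T$ and $\eta=\e^{R-7\kappa'}$. Suppose that from each point of a fixed neighbourhood of $\zeta^\sigma(0)$ starts a $C^1$ curve $[0,T_0]\to\mathcal A$ that solves \eqref{slow} up to an error $\eta$, and that these curves depend continuously on the starting point. Then one of them stays within $C\eta T_0^3$ of $\zeta^\sigma$ on $[0,T_0/2]$.
\end{lem}

\begin{proof}
We use only starting points on the level of $\zeta^\sigma(0)$. The first integrals drift by $O(\eta T_0)$. Passing to the quotient and projecting on the level, we get curves that solve the reduced equation up to $O(\eta T_0)$, as long as they remain near the loop.

Extend the unstable and stable directions of the hyperbolic set of $Z_0$ continuously to a neighbourhood. Fix $\tau_*$ so that in time $\tau_*$, modulo the flow direction, the first is expanded and the second contracted by a factor at least $4$. Through the reduced point $\zeta^\sigma(j\tau_*)$ place a transversal square $Q_j=\{|\xi^u|,|\xi^s|\le\varrho\}$ with these directions as axes. Here $\varrho=C_1\eta T_0$. A curve that meets $Q_j$ at $(\xi^u,\xi^s)$ crosses the next transversal, after a time $\tau_*+O(\varrho)$, at
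\[
(\mu_j\xi^u,\mu_j'\xi^s)+O(\eta T_0)+o(\varrho),\qquad|\mu_j|\ge4,\quad|\mu_j'|\le\tfrac14 .
\]
The crossing point depends continuously on the curve. For large $C_1$ the error is at most $\varrho/2$. Hence, if an interval of curves meets $Q_j$ along an arc joining the sides $\xi^u=\pm\varrho$, a subinterval does the same in $Q_{j+1}$. Starting from the axis $\xi^s=0$ of $Q_0$, we find a curve that meets all the squares.

Its time lag is $O(\varrho T_0)$, so in the quotient it stays within $O(\varrho T_0)$ of $\zeta^\sigma$. The torus acts freely and commutes with the flow. The phase by which the two curves differ therefore changes by $O(\varrho T_0)$ per unit time, which gives the result.
\end{proof}

\subsection{The potential and the chain of frequencies}

Fix a small $\gamma>0$, depending only on $r$ and $\kappa$, and put
\[
D=\e^{-\gamma},\qquad\lambda=\e^{-\kappa'}D^3,\qquad P=\e^{-\kappa'}P_0,\qquad\varpi=\e^\kappa\lambda^{-2}.
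\]
We write $A\lessapprox B$ if $A\le CD^{C_2}B$, where $C_2$ is an absolute constant. Thus $P\lessapprox\lambda$. The interval $[lP,(l+1)P)$ is called block $l$, and $\sigma(t)=\sigma_l$ on it. Let
\[
\tilde u^\sigma(t)=\Psi\big(\e e^{-it\Lambda}\zeta^\sigma(\e^{\kappa'}t)\big),\qquad V=F_R'(v(\tilde u^\sigma)),
\]
and let $\varphi_n=\pi^{-1/2}L_{n/2}(\rho)e^{-\rho/2}$, for even $n$, be the radial eigenfunctions.

A monomial $Q$ in the coordinates of $\mathcal A$ and their conjugates transforms under $\mathbb T^5$ by a character $\chi=e^{i(k\cdot\vartheta+k'\alpha)}$. We write $k\cdot\om=\sum k_i\om_{n_i}$. We have $Q(\zeta^\sigma(\e^{\kappa'}t))=Q^e(t)+\sigma(t)Q^o(t)$, where $Q^e$ and $Q^o$ do not depend on $\sigma$. They are multiplied by $\chi(g)$ when $t$ increases by $P$, their $j$-th derivatives are $O(\e^{j\kappa'})$, and $Q^o$ vanishes near the ends of the blocks. Accordingly
\begin{equation}\label{V}
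V=V^e+\sigma(t)V^o,\qquad V^{e,o}=\e^\kappa\sum_{\kappa\le\deg Q\le R^2}e^{-it\,k\cdot\om}Q^{e,o}(t)W_Q(x).
\end{equation}
By Proposition \ref{nf}(c), the $W_Q$ are bounded in the Schwartz class, and they are $O(\e^{1/2})$ there if $\deg Q>\kappa$. By (d), $W_Q$ is radial if $2k'=k_1+k_2+k_3$.

Let $\mathcal L$ be the set of numbers $k\cdot\om+\beta$, where $\chi$ is the character of a monomial of degree at most $R^2$, $e^{-i\beta P}=\chi(g)$ and $|\beta|\le D/P$. This set is symmetric, contains $0$, and has $O(D)$ elements. By Lemma \ref{dio} and \eqref{rot}, distinct pairs $(\chi,\beta)$ give numbers at least $c/P$ apart. Put $\Omega_0=(\kappa-2)\om_0+2\om_{n_1}$.

\begin{lem}\label{lines}
There is $\Omega_*\in\mathcal L$, with $\Omega_*\to\Omega_0$ as $\e\to0$, with the following property. Let $|\nu|P\le D^{-1/2}$, and let $c(t)=\cos(\nu lP)$ on block $l$. Then
\[
V^e+c(t)V^o=\e^\kappa\sum_{\Omega\in\mathcal L}\sum_{\iota=-1}^1e^{-i(\Omega+\iota\nu)t}W_{\Omega,\iota}(x)+O(\e^\infty)
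\]
in the Schwartz class, where the $W_{\Omega,\iota}=\overline{W_{-\Omega,-\iota}}$ are bounded. The function $W_{0,0}$ is radial and independent of $\nu$, and $W_{\Omega_*,1}$ is radial. If $n,n'$ are even, $\om_n\ge\lambda$ and $\om_{n'}-\om_n=\Omega_*+o(1)$, then
\begin{equation}\label{coupling}
|\langle W_{\Omega_*,1}\varphi_n,\varphi_{n'}\rangle|\ge cM^{-2}\om_n^{-1}.
\end{equation}
\end{lem}

\begin{proof}
On block $l$ write $e^{\mp i\nu lP}Q^o=e^{\mp i\nu t}\cdot e^{\pm i\nu(t-lP)}Q^o$. The last product is smooth and has the properties listed for $Q^o$. Expand it, and $Q^e$, in the functions $e^{-i\beta t}$ with $e^{-i\beta P}=\chi(g)$. The coefficients are $O((M/|\beta P|)^j)$ for all $j$. This gives the expansion. Each element of $\mathcal L$ comes from a single character, so $W_{0,0}$ is radial.

Consider $Q_*=\zeta_0^{\kappa-2}a_1b_1$. By Proposition \ref{loop}(b), $\sup|Q_*^o|\ge c$. The above decay with $j=2$ shows that some coefficient of $Q_*^o$ with $|\beta|P\le CM^2$ has modulus at least $cM^{-2}$. The factor $e^{i\nu(t-lP)}$ changes it by $O(D^{-1/2})$ only. Let $\Omega_*=\Omega_0+\beta$. All monomials with the character of $Q_*$ have radial coefficients, and $Q_*$ is the only one of degree $\kappa$. Since $F^{(\kappa+1)}(0)\ne0$, we get
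\[
W_{\Omega_*,1}=c_*(W_*+o(1)),\qquad|c_*|\ge cM^{-2},\qquad W_*=e^{-(\kappa-2)\rho/2}\psi_{j_1}^2 .
\]

Hilb's formula \cite[Theorem 8.22.4]{Sz} states that $\pi^{1/2}\varphi_n=\mathrm J_0(\sqrt{2n+2}\,|x|)+O(n^{-3/4})$ on bounded sets, where $\mathrm J_0$ is the Bessel function. Lemma \ref{proj}(i) controls large $|x|$ and the term $o(1)$. The asymptotics of $\mathrm J_0$ then give, with $W_*$ regarded as a function of $y=|x|$,
\[
\om_n\langle W_*\varphi_n,\varphi_{n'}\rangle\longrightarrow\frac2\pi\int_0^\infty W_*(y)\cos(\Omega_0y)\,dy .
\]
This is a nonzero constant times $e^{-\Omega_0^2/2\kappa}$ times the value at $\Omega_0$ of a nonzero rational polynomial. But $\Omega_0$ is transcendental, since otherwise $(\Omega_0-2\om_{n_1})^2=(\kappa-2)^2(\om_{n_1}^2-2n_1)$ would make $\om_{n_1}$ algebraic. So the limit is not zero.
\end{proof}

We shall move a wave from a frequency $\mu$ to a frequency $\mu'$ by taking $\nu$ close to $\mu'-\mu-\Omega_*$. Acting on these two modes, the potential produces the time frequencies
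\begin{equation}\label{xi}
\xi=y+\Omega+\iota(\mu'-\mu-\Omega_*),\qquad y\in\{\mu,\mu'\},\quad\Omega\in\mathcal L,\quad\iota\in\{0,\pm1\}.
\end{equation}
The four triples $(y,\Omega,\iota)=(\mu,0,0)$, $(\mu',0,0)$, $(\mu,\Omega_*,1)$, $(\mu',-\Omega_*,-1)$ are resonant by design. We call the other triples \emph{parasitic}.

\begin{lem}\label{chain}
Let $J=\lceil D\lambda\rceil$. There are even integers $n(0),\dots,n(J)$ whose frequencies $\mu_j=\om_{n(j)}$ satisfy
\[
\mu_j=\bar\mu+j\Omega_*+O(D^2/\lambda)\quad\text{for some }\bar\mu\in[\lambda,2\lambda],\qquad\sum_{j<J}d_j^{-1}\lessapprox\lambda^2 .
\]
Here $d_j$ is the minimum of $1/\lambda$ and of the distances to the spectrum of $\Lambda$ of the parasitic frequencies \eqref{xi} with $(\mu,\mu')=(\mu_j,\mu_{j+1})$.
\end{lem}

\begin{proof}
Write $\xi=\mu+q(\mu'-\mu)+\Omega'$, with $\Omega'=\Omega-\iota\Omega_*$ and $q\in\{-1,0,1,2\}$. All the $\om_n^2$ are congruent modulo $2$. Expanding $\xi^2$, we find that the distance from $\xi$ to the spectrum is $\gtrapprox\dz\phi/\lambda$, where
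\[
\phi(\mu,\mu')=\tfrac12q(q-1)(\mu'-\mu)^2+\Omega'\big(\mu+q(\mu'-\mu)\big)+\tfrac12\Omega'^2 .
\]
The designed triples are those with $\Omega'=0$ and $q\in\{0,1\}$. If $\Omega'=0$ and $q\in\{-1,2\}$, then $\phi=\Omega_0^2+o(1)$ and $\dz\phi\ge c$. For the remaining triples, of which there are $O(D)$, we have $|\Omega'|\ge c/P\ge1/\lambda$.

For such a triple put $\phi_j=\phi(\bar\mu+j\Omega_*,\bar\mu+(j+1)\Omega_*)$. It is affine in $\bar\mu$ with slope $\Omega'$. If $\bar\mu$ is uniformly distributed in $[\lambda,2\lambda]$, then $\dz{\phi_j}<\eta$ has probability $O(\eta)$. Thus with probability $1-o(1)$ all $\dz{\phi_j}$ exceed $\lambda^{-2}$, and $\min(\lambda^2,\dz{\phi_j}^{-1})$ has mean $O(\log\lambda)$. We can therefore fix $\bar\mu$ so that the sum of $\dz{\phi_j}^{-1}$ over all $j$ and all these triples is $\lessapprox\lambda$.

Let $K=\lceil D^2\rceil$, and let $\mathcal W_j$ consist of the $K$ frequencies of even index nearest to $\bar\mu+j\Omega_*$. They are within $CK/\lambda$ of that number, and at least $c/(D\lambda)$ apart. It remains to choose $\mu_j\in\mathcal W_j$ so that $\dz{\phi_j}\lessapprox\dz{\phi(\mu_j,\mu_{j+1})}$ for all $j$ and all these triples.

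Up to $O(D/P)$, $\Omega'$ is one of finitely many numbers $k\cdot\om$. If $k=0$ and $q\in\{0,1\}$, then $|\phi-\phi_j|\lessapprox\lambda^{-2}$ on $\mathcal W_j\times\mathcal W_{j+1}$, and every choice works. In the other cases one of the two partial derivatives of $\phi$ stays away from $0$ on the rectangle spanned by $\mathcal W_j\times\mathcal W_{j+1}$, and $|\phi-\phi_j|\le CK/\lambda$ there. Call a pair bad if $\dz\phi<c'/(D\lambda)$ for one of these triples, with $c'$ small. Pairs that are not bad satisfy the required inequality. A given triple makes at most one pair bad in each row, or at most one in each column. So there are at most $CDK\le K^2/4$ bad pairs.

Suppose that at least $K/2$ elements of $\mathcal W_j$ can be reached from $\mathcal W_0$ without using a bad pair. An element of $\mathcal W_{j+1}$ that cannot be reached belongs to at least $K/2$ bad pairs, so there are at most $K/2$ such elements. By induction a path exists.
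\end{proof}

\subsection{Transfer of energy and proof of Theorem \ref{main2}}

The modulation $c(t)$ of Lemma \ref{lines} must be imitated by signs. We use the rounding lemma of B\'ar\'any and Grinberg~\cite{BaG}, whose short proof we recall.

\begin{lem}\label{round}
Let $X_1,\dots,X_n\in\R^q$ have norm at most $1$, and let $c_l\in[-1,1]$. There are signs $\sigma_l$ such that $|\sum_{l\le k}(\sigma_l-c_l)X_l|\le2q$ for every $k$.
\end{lem}

\begin{proof}
At stage $k$ we keep numbers $x_1,\dots,x_k\in[-1,1]$ with $\sum_{l\le k}(x_l-c_l)X_l=0$, at most $q$ of which differ from $\pm1$. Append $x_{k+1}=c_{k+1}$. If $q+1$ numbers now differ from $\pm1$, move them along a linear relation between their vectors until one reaches $\pm1$. Numbers equal to $\pm1$ are never moved again. At the end, round the remaining ones arbitrarily.
\end{proof}

\begin{pro}\label{transfer}
There are signs $\sigma$ and a time $T_1\lessapprox\e^{-r_*}$ with the following property. If $u$ solves \eqref{eq} on $[0,T_1]$, with $\|u\|_s\le\e^{-1/2}$ and $\|u-\tilde u^\sigma\|_d\le\e^{R/2}$, then
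\[
\|\Pi_{n(J)}u(T_1)\|\ge\mathrm{Im}\langle u(0),\varphi_{n(0)}\rangle-\e^{5/4}\lambda^{-s}.
\]
\end{pro}

\begin{proof}
Let $\mathcal Pw=i\dot w-\Lambda w+B(w+\bar w)$, with $B$ as in \eqref{lineq}. Then $\mathcal Pu=f$, and for any $w$
\begin{equation}\label{pair}
\frac d{dt}\mathrm{Im}\langle u,w\rangle=\mathrm{Re}\langle u,\mathcal Pw\rangle-\mathrm{Re}\langle f,w\rangle .
\end{equation}
We construct the signs and a test function $w$, both independent of $u$, on $J$ consecutive time intervals made of whole blocks. Consider step $j$, starting at time $t_j$ (with $t_0=0$). Write $n,n',\mu,\mu'$ for $n(j),n(j+1),\mu_j,\mu_{j+1}$, and put $\eta_j=\varpi/d_j\ge\varpi\lambda$.

\medskip
\textbf{(i)} \emph{The two-level system.} Let
\[
e_0=\frac{\e^\kappa\langle W_{0,0}\varphi_n,\varphi_n\rangle}{2\mu},\qquad
e_1=\frac{\e^\kappa\langle W_{0,0}\varphi_{n'},\varphi_{n'}\rangle}{2\mu'},\qquad
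\nu=\mu'-\mu-\Omega_*+e_0-e_1 .
\]
By Lemma \ref{proj}(i), $e_0$ and $e_1$ are $O(\varpi)$. So $|\nu|P\le CM/D$ and Lemma \ref{lines} applies. The number $\varrho=\e^\kappa\langle W_{\Omega_*,1}\varphi_n,\varphi_{n'}\rangle/(2\sqrt{\mu\mu'})$ is $O(\varpi)$, and $|\varrho|\gtrapprox\varpi$ by \eqref{coupling}. Put
\[
w_0=A(t)e^{-i(\mu-e_0)t}\varphi_n+A'(t)e^{-i(\mu'-e_1)t}\varphi_{n'},\qquad i\dot A=-\bar\varrho A',\quad i\dot A'=-\varrho A ,
\]
with $A'(t_j)=0$ and $|A(t_j)|=1$. After a time $\pi/(2|\varrho|)$ we have $A=0$. We round this duration up to a multiple $\tau_j\lessapprox1/\varpi$ of $P$, and set $t_{j+1}=t_j+\tau_j$. Then $|A(t_{j+1})|\le|\varrho|P\lessapprox\eta_j$. We choose the initial phases so that $w_0(0)=\varphi_{n(0)}$ and the jump of $w_0$ at $t_{j+1}$ is $\lessapprox\eta_j$. The total time is $T_1=t_J\lessapprox\lambda/\varpi\lessapprox\e^{-r_*}$.

Write $V=(V^e+cV^o)+(\sigma-c)V^o$, and accordingly $\mathcal Pw_0=r_1+r_2$, where $r_2$ contains the factor $\sigma-c$. By Lemma \ref{proj}(ii), the components of $r_1,r_2$ with $|\om_{n''}-\mu|>D$ are $O(\e^\infty)$ in $L^2$, and we discard them. For the other $n''$ and for $W$ bounded in the Schwartz class, Lemma \ref{proj}(i) gives
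\begin{equation}\label{block}
\e^\kappa\|\Pi_{n''}\Lambda^{-1/2}W\Lambda^{-1/2}\varphi_n\|\le C\varpi ,
\end{equation}
and likewise for $\varphi_{n'}$. We remove $r_1$ and $r_2$ by correctors, measured in the norm $\|\cdot\|_*=\sum_{n''}\|\Pi_{n''}\cdot\|$.

\medskip
\textbf{(ii)} \emph{The term $r_1$.} The functions $W_{0,0}$ and $W_{\pm\Omega_*,\pm1}$ are radial. So the resonant components of the four designed triples are multiples of $\varphi_n,\varphi_{n'}$, and they cancel $(i\partial_t-\Lambda)w_0$ exactly, by the choice of $\nu$ and the equations for $A,A'$.

What remains is a sum of terms $e^{-i\xi t}a(t)X$, where $X$ is in the range of some $\Pi_{n''}$, $\|X\|\le C\varpi$, $|a|\le1$ and $|\dot a|\le C\varpi$. Either $\xi$ is within $O(\varpi)$ of a frequency \eqref{xi}, or $\xi<0$ (the terms coming from $\bar w_0$). Lemma \ref{chain} gives $d_j\gtrapprox\lambda^{-2}$, which is much larger than $\varpi$. Summing over the levels, we thus find $\sum|\xi-\om_{n''}|^{-1}\lessapprox d_j^{-1}$. Hence $w_1=-\sum(\xi-\om_{n''})^{-1}e^{-i\xi t}aX$ satisfies
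\[
\|w_1\|_*\lessapprox\eta_j,\qquad\|(i\partial_t-\Lambda)w_1+r_1\|\lessapprox\varpi\eta_j .
\]

\medskip
\textbf{(iii)} \emph{The term $r_2$.} Let $w_2=i\int_{t_j}^te^{-i(t-t')\Lambda}r_2(t')dt'$, so that $(i\partial_t-\Lambda)w_2+r_2=0$. By \eqref{V} and \eqref{block}, $e^{it\om_{n''}}\Pi_{n''}w_2$ is a sum of $O(1)$ fixed vectors of norm $O(\varpi)$, multiplied by scalar integrals
\[
\int_{t_j}^t(\sigma-c)(t')\,Q^o(t')\,a(t')\,e^{i\delta t'}dt',\qquad\delta=\om_{n''}\mp y-k\cdot\om,\quad y\in\{\mu,\mu'\}.
\]
Here $a$ is one of $Ae^{ie_0t}$, $A'e^{ie_1t}$ or their conjugates. Since $Q^o$ vanishes near the ends of the blocks, the amplitude is smooth, and its $i$-th derivative is $O(\e^{i\kappa'})$ whatever the signs.

If $|\delta|\ge D\e^{\kappa'}$, repeated integration by parts bounds the integral by $C/|\delta|+O(\e^\infty)$. The sum of these bounds is $\lessapprox\lambda$. The number of integrals with $|\delta|<D\e^{\kappa'}$ is $O(D^5)$. Their contributions from block $l$ form a vector $(\sigma_l-c_l)X_l$, where $X_l$ has $O(D^5)$ entries of size $O(P)$ and does not depend on the signs. We choose the signs of step $j$ by Lemma \ref{round}. Then these integrals are $\lessapprox P\lessapprox\lambda$ during the whole step, and $\|w_2\|_*\lessapprox\varpi\lambda\le\eta_j$.

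\medskip
\textbf{(iv)} \emph{Conclusion.} Put $w'=w_1+w_2$ and $w=w_0+w'$. Then
\[
\mathcal Pw=B(w'+\bar w')+r_3+O(\e^\infty),\qquad\|r_3\|\lessapprox\varpi\eta_j ,
\]
and $w$, $r_3$ have frequencies within $D$ of $\mu$. Let $u'$ be the part of $u$ with frequencies within $2D$ of $\mu$. By Lemma \ref{proj}(ii) we may replace $u$ by $u'$ in \eqref{pair}, up to $O(\e^\infty)$. By \eqref{moser} and the assumption on $u$,
\[
\|u'\|+\|(i\partial_t-\Lambda)u'\|_1\le C\e^{-1/2}\lambda^{-s}.
\]
Since $\tau_j\ge\lambda$, Lemma \ref{smooth} gives $\int_{t_j}^{t_{j+1}}\|\jx^{-1}\Lambda^{-1/2}u'\|dt\le C\tau_j\lambda^{-1}\e^{-1/2}\lambda^{-s}$. Also $\|\jx^{-1}\Lambda^{-1/2}w'\|\le C\lambda^{-1}\|w'\|_*$ and $\|\jx^2V\|_{L^\infty}\le C\e^\kappa$. Therefore
\[
\int_{t_j}^{t_{j+1}}|\langle u,\mathcal Pw\rangle|\,dt\lessapprox\tau_j\varpi\eta_j\e^{-1/2}\lambda^{-s}\lessapprox\eta_j\e^{-1/2}\lambda^{-s}.
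\]
The same bound holds for the errors made at the ends of the step by dropping $w'$ and by the jump of $w_0$. By \eqref{lineq}, the term with $f$ contributes $O(T_1\e^{R/2-1}\lambda^{-s})$ in all. Lemma \ref{chain} gives $\sum\eta_j\lessapprox\varpi\lambda^2=\e^\kappa$. So the total variation of $\mathrm{Im}\langle u,w_0\rangle$ is $\lessapprox\e^{\kappa-1/2}\lambda^{-s}$. As $\kappa\ge2$, this is less than $\e^{5/4}\lambda^{-s}$ when $\gamma$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
It suffices to find data with $\|u(0)\|_s\le C\e$ whose solution reaches the size $\e^{-1/2}$ before time $T$. Indeed, we can then divide $\e$ by a constant and start from a slightly smaller $r$. Choose $\gamma$ so small that $T_1\le T/2$, take $s\ge2/\gamma$ large, and let $\sigma$ be given by Proposition \ref{transfer}.

For $\zeta\in\mathcal A$ near $\zeta^\sigma(0)$ consider the data
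\[
u(0)=\Phi^{-1}(\e\zeta)+i\e\lambda^{-s}\varphi_{n(0)} .
\]
The local inverse of $\Phi$ exists by Proposition \ref{nf}(c) and the contraction principle. These data are Schwartz functions, invariant under the rotation of angle $2\pi/\ell$, and $\|u(0)\|_s\le C\e$. Suppose that none of the corresponding solutions reaches the size $\e^{-1/2}$ in $\sH^s$ before time $T$. Then they all exist on $[0,T]$ and depend continuously on $\zeta$.

Apply \eqref{z} in $\sH^d$. We have $z(0)=\e\zeta$ and $\|\Pi_{>N}u\|_d\le\e^R$. Since $Y$ conserves every $\|\Pi_nz\|$, a continuity argument shows that $\|u\|_d\le C\e$ on $[0,T]$, and that the component of $z$ orthogonal to $\mathcal A$ is $O(T\e^R)$. The component in $\mathcal A$, written in the variables of \eqref{slow}, solves that equation up to $O(T\e^{R-1-\kappa'})$, which is at most $\e^{R-7\kappa'}$. By Lemma \ref{shadow}, for one choice of $\zeta$ it stays within $C\e^{R-19\kappa'}$ of $\zeta^\sigma$ for $t\le T/2$. For this solution, \eqref{z} gives $\|u-\tilde u^\sigma\|_d\le\e^{R/2}$ on $[0,T_1]$.

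Proposition \ref{transfer} now yields $\|\Pi_{n(J)}u(T_1)\|\ge\frac12\e\lambda^{-s}$. Since $\mu_J\ge D\lambda$,
\[
\|u(T_1)\|_s\ge\tfrac12\e D^s\ge\tfrac12\e^{-1}.
\]
This contradicts our assumption and proves the theorem.
\end{proof}

\end{document}
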